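\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{geometry}
\title{Origami Surfaces with Few Vertices in High Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\C{\mathbf{C}}
\def\H{\mathbf{H}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}

\begin{document}
\maketitle

\begin{abstract}
An {\it origami surface\/} is an embedded polyhedral surface whose cone
angles all equal $2\pi$. It lies in $\R^3$ if its genus is $1$ and in
$\H^3$ if its genus is larger. Schwartz proved that the minimum number
of vertices in genus $1$ is $8$. We prove that the minimum in genus $g$
has order $\sqrt g$. The best previous upper bound was $5g+3$. Along the
way we embed a polyhedral surface of genus $g$ in $\R^3$ using
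$6\sqrt g+O(1)$ vertices, improving the bound $O(g/\log g)$.
\end{abstract}

\section{Introduction}

\subsection{Context and Main Results}

By a {\it polyhedral surface\/} we mean a closed connected surface that
is embedded in $\R^3$, or in hyperbolic space $\H^3$, as a finite
simplicial complex of geodesic triangles. It is an {\it origami
surface\/} if the angles at each vertex add up to $2\pi$. By the
Gauss--Bonnet Theorem, an origami surface in $\R^3$ is a flat torus,
known as a {\it paper torus\/}, and an origami surface in $\H^3$ is a
hyperbolic surface of genus at least $2$. Let $v(g)$ be the smallest
number of vertices of an origami surface of genus $g \geq 1$.

The main theorem of R. E. Schwartz's paper [{\bf S\/}] is that $v(1)=8$.
P. Doyle and Schwartz [{\bf DS\/}] then realized almost every flat torus
with $8$ vertices, F. Lander [{\bf L\/}] realized the square and
hexagonal tori, and Doyle, Lander, Schwartz and S. Trettel
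[{\bf DLST\/}] realized them all. So the vertex problem is completely
solved in genus $1$.

Much less is known in higher genus. Z. Zou [{\bf Zo\/}] proved that
$v(2)=10$. Very recently A. Rajwani [{\bf R\/}] proved that
$v(g) \leq 5g+3$ for all $g \geq 2$. In the other direction, a
triangulated surface of genus $g$ with $V$ vertices has $3V+6g-6$ edges,
and this number is at most $\binom V2$. This gives Heawood's bound
\begin{equation}
\label{heawood}
v(g) \geq \frac{7+\sqrt{1+48g}}{2}>\sqrt{12g}.
\end{equation}
Our main result closes the gap between $\sqrt g$ and $g$.

\begin{theorem}
\label{one}
For each $g \geq 6$ there is an origami surface of genus $g$ in $\H^3$
with $48 \lceil \sqrt{g-3}\,\rceil+36$ vertices. Hence
$v(g)=\Theta(\sqrt g)$.
\end{theorem}

As far as I know, the order $\sqrt g$ had not been reached even with no
condition on the cone angles. The record, $O(g/\log g)$ vertices, dates
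from the 1983 paper of P. McMullen, C. Schulz and J. Wills
[{\bf MSW\/}]. G. Ziegler's survey [{\bf Zi\/}] discusses the problem of
improving it. We solve that problem first.

\begin{theorem}
\label{two}
For each $g \geq 0$ there is a polyhedral surface of genus $g$ in $\R^3$
with $6 \lceil \sqrt g\,\rceil+6$ vertices.
\end{theorem}

By Heawood's bound, both results are optimal up to a constant factor.
They do not give the exact minimum, as [{\bf S\/}] and [{\bf Zo\/}] do
in genus $1$ and $2$. The count in Theorem \ref{one} is smaller than
Rajwani's for all $g \geq 113$. The proofs use no computer.

\subsection{Books}

We will put most of the vertices very near a line, the {\it spine\/}.
The others, the {\it apexes\/}, lie in distinct half-planes bounded by
the spine, like the pages of a book. Each triangle has two vertices near
the spine and one apex. A plane perpendicular to the spine therefore
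cuts the surface in a collection of wedges. We keep the wedges apart by
moving the spine vertices off the spine by amounts that grow like the
powers of a large number. With $6n$ vertices this makes room for about
$4n^2$ triangles, and proves Theorem \ref{two}.

The triangles follow the pattern of the classical triangular embedding
of the graph $K_{n,n,n}$, as in [{\bf RY\/}]. What is new is the
realization in space.

\subsection{Cone Angles}

A book stays embedded when we slide its vertices along the spine,
keeping their order, or move its apexes within their pages. This gives
each vertex a parameter with which to adjust its cone angle. Some
vertices cannot reach $2\pi$ this way. We pair these up and run a thin
handle along the edge joining each pair. A fixed point theorem then
makes all the cone angles exact at once.

The idea of computing on a collapsed configuration and then opening it
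up comes from [{\bf DS\/}], [{\bf L\/}] and [{\bf DLST\/}], where the
torus collapses into a plane. Our handles are modeled on the diplotori
of U. Brehm [{\bf B\/}].

\newpage

\section{Proof of Theorem \ref{two}}

\subsection{Separation}

We represent $p \in \R^3$ by the vector $(1,p) \in \R^4$ or any positive
multiple of it. Vectors $(0,p)$ are points at infinity. A simplex is the
positive cone on a linearly independent set.

Call two finite sets of labeled vectors {\it separated\/} if some linear
functional vanishes on the vertices they share, is positive on the rest
of the first set, and is negative on the rest of the second. We use two
standard facts. Two simplices are separated if and only if they
intersect exactly in the face spanned by their shared vertices. Also,
when the shared vertices are linearly independent, separation survives
small perturbations. In particular, being embedded is an open condition.

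\subsection{The Wedge Lemma}

A {\it book\/} is a triangulated surface whose vertices are divided into
{\it spine vertices\/} and {\it apexes\/}, so that each triangle has
exactly one apex. An edge between two spine vertices is a {\it spine
edge\/}. It comes with two apexes, those of its two triangles.

We give each spine vertex $z$ a {\it time\/} $t(z) \in \R$ and a
{\it displacement\/} $d(z) \in \R^2$. We give the apexes distinct unit
vectors $\hat a \in \R^2$, their {\it directions\/}. We assume that the
two ends of a spine edge $e$ have different times, and that its two
apexes do not have opposite directions. Define
\begin{itemize}
\item $I(e)$, the closed interval between the times of the ends of $e$;
\item $d_e: I(e) \to \R^2$, the affine interpolation of their
displacements;
\item $C(e)$, the {\it sector\/} of $e$, which is the closed convex cone
spanned by the directions of its two apexes.
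\end{itemize}

The {\it model\/} of the book puts $z$ at $(1,t(z),d(z))$ and puts $a$
at infinity, at $(0,0,\hat a)$. At time $t \in I(e)$, the two triangles
on $e$ appear as the two rays bounding the {\it wedge\/}
$W_e(t)=d_e(t)+C(e)$. We consider two conditions.

\medskip
\noindent{\bf Nesting:\/} Any two distinct spine edges satisfy one of
the following, when they are named $e,f$ in a suitable order.
\begin{enumerate}
\item[(a)] $I(e) \cap I(f)$ is empty or consists only of the time of a
common vertex.
\item[(b)] $C(e)$ and $C(f)$ have disjoint interiors.
\item[(c)] $I(e) \subset I(f)$ and $C(f) \subset C(e)$.
\end{enumerate}

\noindent{\bf Clearance:\/} If $z$ is a spine vertex with
$t(z) \in I(e)$, and $z$ is not an end of $e$, then
$d_e(t(z))-d(z) \in {\rm int\/}\ C(e)$.

\begin{lemma}[Wedge]
Assume Nesting and Clearance. Suppose $t \in I(e) \cap I(f)$ is not the
time of a common vertex of $e$ and $f$. In case (b), $W_e(t)$ and
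$W_f(t)$ are disjoint. In case (c),
$W_f(t) \subset d_e(t)+{\rm int\/}\ C(f)$. Consequently, the model is
embedded.
\end{lemma}

\startproof
The function $d_e-d_f$ is affine on $J=I(e) \cap I(f)$. At an endpoint
of $J$, either there is a common vertex and this function vanishes, or
else Clearance applies. The former cannot happen at both endpoints.

In case (b), take a nonzero linear functional $\ell$ with $\ell \geq 0$
on $C(e)$ and $\ell \leq 0$ on $C(f)$. At an endpoint where Clearance
applies, either $d_e-d_f \in {\rm int\/}\ C(e)$ or
$d_f-d_e \in {\rm int\/}\ C(f)$. Either way $\ell(d_e-d_f)>0$. So this
inequality holds at $t$, and $\ell$ separates the wedges.

In case (c), the endpoints of $J$ are the times of the ends of $e$.
Clearance and convexity give $d_f(t)-d_e(t) \in {\rm int\/}\ C(f)$,
which proves the inclusion. Hence $W_f(t)$ lies in the interior of
$W_e(t)$.

In both cases the rays of $e$ miss the rays of $f$. At the time of a
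common vertex the rays start at the same point, and two of them overlap
only if they have the same apex. In that case they form a common edge.
Finally, the only point of a triangle at infinity is its apex.
\endproof

Now we bring the apexes in from infinity. Write $\R^3=\R \times \R^2$.

\begin{lemma}[Spine]
Suppose the model is embedded. Put each apex $a$ at any point
$(t_a,r_a\hat a)$ with $r_a>0$, and put each spine vertex $z$ at
$(t(z),\eta\, d(z))$. The result is embedded for all sufficiently small
$\eta>0$, uniformly over compact families of data.
\end{lemma}

\startproof
Apply the linear map of $\R^4$ that divides the last two coordinates by
$\eta$. The spine vertices go to their positions in the model. The apex
$a$ goes to a positive multiple of $(\eta,\eta t_a,r_a\hat a)$, which
tends to its position in the model as $\eta \to 0$. Now use openness.
\endproof

\subsection{The Core}

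Fix $n \geq 1$ and an integer $E$ with $2n-1 \leq E \leq n^2$. Choose a
Young diagram $Y \subset \{1,\ldots,n\}^2$ with $E$ cells that contains
$(1,n)$ and $(n,1)$. Being a Young diagram means that if $(j,m) \in Y$
then $(j',m') \in Y$ whenever $1 \leq j' \leq j$ and $1 \leq m' \leq m$.

There are $2n$ {\it stations\/}, each with two spine vertices called
{\it twins\/}. The $j$th left station has the {\it inner\/} twin $u_j$
and the {\it outer\/} twin $u_j'$. The $m$th right station has $w_m$ and
$w_m'$. Their times increase in the order
\begin{equation}
\label{order}
u_n',\ u_n,\ \ldots,\ u_1',\ u_1,\quad w_1,\ w_1',\ \ldots,\ w_n,\ w_n'.
\end{equation}
There are $2n$ apexes $a_i$, where $i \in \Z+\frac12$ and $|i|<n$. For
each cell $(j,m) \in Y$ we take the two {\it core edges\/} $u_jw_m$ and
$u_j'w_m'$. We join each of them to both $a_{m-j-1/2}$ and
$a_{m-j+1/2}$. This gives $4E$ {\it core triangles\/}.

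Let $K$ be large. We set
\begin{align*}
d(u_j)&=(K^{6j},0), & d(w_m)&=(0,K^{6m}),\\
d(u_j')&=(K^{6j+1},0), & d(w_m')&=(0,K^{6m+1}),
\end{align*}
and we let $\hat a_i$ point along $(1,K^{6i})$. So the sector over the
cell $(j,m)$ is the part of the first quadrant with slopes between
$K^{6(m-j)-3}$ and $K^{6(m-j)+3}$.

We will often describe only the left stations. The right ones are
obtained by the {\it mirror rule\/}: reverse time, swap the coordinates
of $\R^2$, transpose $Y$, and exchange $a_i$ with $a_{-i}$.

\begin{lemma}[Core]
For any times ordered as in (\ref{order}) and all large $K$, the core
edges satisfy Nesting, and they satisfy Clearance with respect to the
twins.
\end{lemma}

\startproof
Core edges with different values of $m-j$ have sectors with disjoint
interiors. Those with the same value have equal sectors and nested
intervals. This is Nesting.

Let $e$ be a core edge over $(j,m)$. At an interior time of $I(e)$,
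\begin{equation}
\label{interp}
d_e=(\alpha K^{6j+\delta},\ \beta K^{6m+\delta}),
\end{equation}
where $\delta \in \{0,1\}$ and $\alpha,\beta \in (0,1)$ do not depend on
$K$. A twin whose time is inside $I(e)$ has a displacement with one
nonzero coordinate. This coordinate is a lower power of $K$ than the
corresponding power in Equation \ref{interp}. So the difference lies in
the first quadrant and has slope comparable to $K^{6(m-j)}$.
\endproof

Next we describe the links in the core. Suppose the $j$th row of $Y$ has
$m_j$ cells. The link of $u_j$ is a path that starts at $a_{1/2-j}$,
alternates between the $w$ and the $a$ vertices, and ends at
$a_{m_j-j+1/2}$. The link of $u_j'$ is a path with the same ends. We
call these ends the {\it first\/} and {\it last\/} apexes of the
station.

The cells of $Y$ on the two diagonals $m-j=i \pm \frac12$ form an
initial segment of a staircase, in which consecutive cells share a
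station. So the link of $a_i$ consists of two parallel paths, one
through inner twins and one through outer twins. The two stations at the
ends of these paths are exactly the ones having $a_i$ as first or last
apex. The staircase has one cell for the two {\it extreme\/} apexes
$a_{\pm(n-1/2)}$. For the other apexes it has between $2$ and $2n$
cells.

\subsection{Closing Up}

At each station, add the spine edge between the twins and join it to the
first and last apexes. We call these two triangles the {\it wall\/} of
the station. By the description above, every link is now a single cycle.
The first row and column of $Y$, together with the walls, show that the
surface is connected. It has $6n$ vertices and $4E+4n$ triangles, so its
Euler characteristic is $4n-2E$.

Let $e$ be the edge between two twins. No other vertex has its time in
$I(e)$, so Clearance holds for $e$. The sector $C(e)$ is a union of core
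sectors. A core edge $f$ that overlaps $e$ in more than one instant has
$I(e) \subset I(f)$, and $C(f)$ either lies in $C(e)$ or misses its
interior. Hence Nesting holds too.

By the Wedge and Spine Lemmas, the surface embeds in $\R^3$. So it is
orientable, and its genus is
\begin{equation}
\label{genus}
E-2n+1.
\end{equation}
Taking $n=\lceil \sqrt g\,\rceil+1$ and $E=g+2n-1$ proves Theorem
\ref{two}.

\newpage

\section{Proof of Theorem \ref{one}}

Put $E=g-3$ and $n=\lceil \sqrt E\,\rceil$. Since $g \geq 6$ we have
$n \geq 2$ and $2n-1 \leq E \leq n^2$. We use the core built from these
numbers. This chapter has three parameters, chosen in this order: a
large $L$, a large $K$, and a small $\eta$. We put $\epsilon=e^{-L}$.
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $L \to \infty$ with $n$
fixed, and they are uniform in $K$ and all other choices.

\subsection{A Modified Book}

An inner twin on a wall has neighbors in both directions along the
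spine, and this makes its cone angle too large. So we replace the walls.
At the $j$th left station we add two spine vertices $x_j,x_j'$, the
{\it joints\/}, and a {\it back apex\/} $b_j$. In place of the wall we
use the following $8$ triangles.
\begin{itemize}
\item Join $u_jx_j$ and $u_j'x_j$ to both $b_j$ and the first apex.
\item Join $u_jx_j'$ and $u_j'x_j'$ to both $b_j$ and the last apex.
\end{itemize}
We call these four spine edges {\it station edges\/}. We set
$$d(x_j)=(0,0), \hskip 30pt d(x_j')=(-K^{6j+2},0),$$
and we let $\hat b_j$ point along $-(1,K^{5-6j})$. The mirror rule gives
the right stations, whose joints we call $y_m,y_m'$.

We have replaced each wall by a disk with the same boundary. So the new
book $B$ has $12n$ vertices and genus $E-2n+1$.

The slope of $\hat b_j$ is strictly between the slopes of the first and
last apexes. Hence the sector of the edges ending at $x_j$ runs
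counterclockwise from $\hat b_j$ to the first apex. Its interior
contains every nonzero vector of the closed fourth quadrant. The sector
of the edges ending at $x_j'$ runs counterclockwise from the last apex
to $\hat b_j$. Its interior contains every nonzero vector of the closed
second quadrant.

\subsection{The Collapsed Configuration}

We use the Klein model of $\H^3$, the unit ball in $\R \times \R^2$.
Geodesic triangles are ordinary triangles there, so the previous chapter
applies. The spine is the first axis. We parametrize it by arc length
$s$, so that time is $\tanh s$. A point of $\H^3$ is determined by its
{\it foot\/} on the spine, its {\it height\/} above the spine, and its
direction in $\R^2$.

We need two facts about a point of height $r$. From that point, the
whole spine subtends the angle $2\arccos(\tanh r)$, which is bisected by
the perpendicular. From a point of the spine at distance $D$ from the
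foot, the angle $\varphi$ between the foot and the point satisfies
\begin{equation}
\label{trig}
\tan \varphi=\frac{\tanh r}{\sinh D}.
\end{equation}

For now we put the spine vertices exactly on the spine. Let
$\sigma_j=4^jL$. Here are the positions, up to the mirror rule.
\begin{enumerate}
\item $u_j'$ is at $-\sigma_j-L$. The apex $b_j$ has foot $-\sigma_j$
and height $L$.
\item $u_j$ is at $-(\sigma_j+\log q)/2$, where $q \in [1.1,\,n+2]$.
\item $x_j$ and $x_j'$ are at $-(\sigma_j+\log q)/2$, where
$q \in [0.5,\,1.05]$. The one exception is $x_1'$, which is at $+L$.
\item Each $a_i$ has foot $0$. The two extreme apexes have height $L$.
Each of the others has a height $r$ with
$\rho=\tanh r \in [0.6,\,\cos\frac{\pi}{8n}]$.
\end{enumerate}
Each vertex that involves a $q$ or a $\rho$ has its own independent copy
of this parameter. For large $L$, the spine vertices of a left station
come in the order $u_j'$, $u_j$, joints. Different stations occupy
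disjoint intervals, except that $x_1'$ and $y_1'$ pass each other.

The vertices with no parameter come in pairs. A {\it site\/} is one of
the following triangles $(z,c,o)$ of $B$, or its mirror counterpart:
$$(u_j',\ b_j,\ x_j)\quad (j=1,\ldots,n), \hskip 30pt
(x_1',\ a_{n-1/2},\ u_1').$$
The first kind are {\it back sites\/} and the second kind are
{\it front sites\/}. There are $2n+2$ sites. Each vertex with no
parameter is the $z$ or the $c$ of exactly one site.

At each site, $c$ has height $L$ and its foot is at distance $L$ from
$z$. As seen from $z$, the feet of all the neighbors of $z$, including
$o$, are at or beyond the foot of $c$. The neighbors of $c$ lie on the
spine. The two facts above now give the following.

\medskip
\noindent{\bf The Needle Property:\/} Every neighbor of $z$ in $B$ is at
distance at least $L$ from $z$, and is seen from $z$ within angle
$O(\epsilon)$ of $c$. The angle between $o$ and $c$ is at least
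$(2-o(1))\epsilon$. The same is true with $z$ and $c$ exchanged.

\subsection{The Handles}

The {\it drum\/} is the torus with vertices $P_k,Q_k$, for
$k \in \Z/10$, and the $40$ triangles
$$P_kQ_{k-1}Q_k, \quad P_kP_{k+1}Q_k, \quad
P_kQ_{k+1}Q_{k+2}, \quad P_kP_{k+1}Q_{k+2}.$$
The cycles $P_0 \ldots P_9$ and $Q_0 \ldots Q_9$ are its {\it rims\/}.

\begin{lemma}[Drum]
There are $\zeta_k,\xi_k \in \C$ such that the vectors
$P_k=(1,0,\zeta_k)$ and $Q_k=(0,1,\xi_k)$ in $\R^2 \times \C$ embed the
drum. Moreover, $\zeta_0=\xi_0=0$, $\arg \zeta_1=\pi/3$, and the other
$17$ numbers are nonzero with arguments in $[\pi/6,\pi/3)$.
\end{lemma}

\startproof
Start in $\C \times \R$ with $P_k=(e^{2k\pi i/10},0)$ and
$Q_k=(e^{(2k+1)\pi i/10},1)$. The triangles of the first two kinds are
the lateral faces of a convex antiprism. At each level $\tau \in (0,1)$,
the remaining triangles cut out a polygon in the interior of the
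antiprism. Its vertices are $G(3\pi/10)$, $G(5\pi/10)$ and their
rotations by multiples of $2\pi/10$, where
$G(\delta)=1-\tau+\tau e^{i\delta}$. For $0 \leq \delta \leq \pi/2$,
$$\frac{d}{d\delta}\arg G=
\frac{\tau^2+\tau(1-\tau)\cos\delta}
{\tau^2+(1-\tau)^2+2\tau(1-\tau)\cos\delta} \in (0,1).$$
So the argument increases strictly along the polygon, by $2\pi$ in all,
and the polygon is simple. Hence the drum is embedded.

Now shear so that the edge $P_0Q_0$ lies over $0 \in \C$. This is an
edge of the antiprism, with faces $P_0Q_0P_1$ and $P_0Q_0Q_{-1}$. So the
other vertices project into a cone of angle less than $\pi$, with $P_1$
alone on one boundary ray. A real linear map of $\C$ puts this cone in
the stated position.
\endproof

We attach a drum at each site $(z,c,o)$. We identify $P_0=z$ and
$Q_0=c$, delete the triangles $zco$ and $zcP_1$, and add the triangles
$zP_1o$ and $cP_1o$. Equivalently, we subdivide the face $zcP_1$ of the
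drum at $o$ and take the connected sum with $B$ along $zco$. We call the
part that replaces $zco$ a {\it handle\/}. Each handle adds $18$
vertices and raises the genus by $1$. The resulting surface $\Sigma$ has
\begin{equation}
\label{count}
48n+36 \ \text{ vertices and genus } \ (E-2n+1)+(2n+2)=g.
\end{equation}

It remains to position the new vertices. Let $N \in \R^2$ be the unit
vector perpendicular to $\hat c$ on the side of the sector $C(zo)$. At a
left site, $N$ is $\hat c$ turned counterclockwise. Let $U$ be the
quarter-plane spanned by $\hat c$ and $N$. The description of the
sectors above shows that $U \subset C(zo)$, and that $U$ misses the
interior of every core sector.

Regard $z$ and $c$ as unit timelike vectors in the Lorentz space
$\R^{1,3}$. Their orthogonal complement is a Euclidean plane. It has an
orthonormal basis $\nu,(0,0,N)$, where $\nu$ is the normal to the line
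$zc$ in the plane $zco$ that points away from $o$. We identify this
complement with $\C$ by calling these vectors $1$ and $i$. Let $T$ be
the unit tangent at $z$ toward $c$, and let $T'$ be the unit tangent at
$c$ toward $z$. We put
\begin{equation}
\label{rims}
P_k=z+\epsilon\lambda\zeta_k+\epsilon^2h_kT, \hskip 25pt
Q_k=c+\epsilon\lambda'\xi_k+\epsilon^2h_k'T'.
\end{equation}
Here $h_0=h_0'=0$. We will choose $\lambda,\lambda'>0$ and $h_k,h_k'$ so
that they, along with $1/\lambda$ and $1/\lambda'$, are all $O(1)$.

\subsection{The Proof Modulo Two Lemmas}

Give each rim vertex a parameter $\gamma \in [-\frac1{20},\frac1{20}]$.
Now every vertex of $\Sigma$ has exactly one parameter, and together the
parameters range over a box $\cal B$. Let $\theta(v)$ denote the cone
angle at $v$.

\begin{lemma}[Angle]
For large $L$ and any $K>1$, we can choose the numbers in Equation
\ref{rims} as continuous functions on $\cal B$, obeying the stated
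bounds, so that the following holds in the collapsed configuration. For
each vertex $v$, the function $\theta(v)-2\pi$ is positive on one of the
two facets of $\cal B$ where the parameter of $v$ is extreme, and is
negative on the other.
\end{lemma}

We {\it open\/} the configuration by moving each spine vertex $z$ to
$(t(z),\eta\,d(z))$. The other vertices stay where they are.

\begin{lemma}[Embedding]
Suppose $L$ is large, $K$ is large compared to $L$, and $\eta>0$ is
small compared to both. Then the opened surface $\Sigma$ is embedded at
every point of $\cal B$.
\end{lemma}

The Poincar\'e--Miranda Theorem [{\bf M\/}] says that a continuous map
from a box in $\R^k$ to $\R^k$ has a zero if, for each $i$, its $i$th
coordinate has opposite signs on the $i$th pair of opposite facets.

No triangle of the collapsed configuration is degenerate. So the cone
angles are continuous at $\eta=0$, and the signs in the Angle Lemma
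persist for small $\eta$. Hence there is a point of $\cal B$ at which
all the cone angles of the opened surface equal $2\pi$. By the Embedding
Lemma, this is an origami surface. Together with (\ref{heawood}) and
(\ref{count}), this proves Theorem \ref{one}.

\subsection{Proof of the Angle Lemma}

\noindent{\bf Case 1: The non-extreme apexes $a_i$.\/}
Such an apex lies in $k$ core triangles, where $4 \leq k \leq 4n$. The
spine vertices of these triangles are far away on opposite sides of the
foot. In its other four triangles, the spine vertices are far away on
the same side. Hence
$$\theta(a_i)=2k\arccos\rho+o(1).$$
This exceeds $2\pi$ when $\rho=0.6$, because $\arccos 0.6>\pi/4$. It is
at most $\pi+o(1)$ when $\rho=\cos\frac{\pi}{8n}$.

\medskip
\noindent{\bf Case 2: The inner twins and the joints other than
$x_1',y_1'$.\/}
Consider such a vertex in the $j$th left station, with parameter $q$.
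Put $\kappa=2e^{-\sigma_j/2}q^{-1/2}$. Let $\rho_i \in [0.6,1]$ be the
hyperbolic tangent of the height of $a_i$. By Equation \ref{trig}, our
vertex sees $a_i$ at angle $\kappa(\rho_i+o(1))$ from the forward
direction of the spine. It sees $b_j$ at angle $\kappa(q+o(1))$ from the
backward direction. Each adjacent apex occurs in two of its triangles.

The spine neighbors of $u_j$ are all in the forward direction. Therefore
$$\theta(u_j)=2\pi+2\kappa\Big(\sum \rho_i-q+o(1)\Big).$$
The sum is over the adjacent $a_i$. There are between $2$ and $n+1$ of
these, so the sum lies in $[1.2,\,n+1]$. This gives opposite signs at
$q=1.1$ and $q=n+2$.

The spine neighbors of a joint $x$ are in the backward direction, and
$x$ is adjacent to only one $a_i$. Therefore
$$\theta(x)=2\pi+2\kappa\big(q-\rho_i+o(1)\big).$$
This gives opposite signs at $q=0.5$ and $q=1.05$. When $x=x_j$ we must
also account for the handle. It changes $\theta(x)$ by at most twice the
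angle at $x$ between $u_j'$ and $P_1$. These two points are
$O(\epsilon)$ apart and at distance more than $\sigma_j/2$ from $x$. So
the change is $o(\kappa)$.

\medskip
\noindent{\bf Case 3: The rim vertices.\/}
We treat the rim $P_0 \ldots P_9$ of a site. The other rim has the same
treatment. Recenter the Klein model at $z$, with coordinates
$\C \times \R$ and with $T$ vertical. Then
$P_k=(\epsilon\lambda\zeta_k,\ \epsilon^2h_k)$. Hyperbolic and Euclidean
angles at $P_k$ agree up to $O(\epsilon^2)$.

Call a neighbor of the rim {\it far\/} if it is not on the rim. Each far
neighbor $F$ is within hyperbolic distance $O(\epsilon)$ of a neighbor
$F_0$ of $z$ in $B$. (If $F$ is on another rim, $F_0$ is vertex $0$ of
that rim. Otherwise $F_0=F$.) By the Needle Property,
$$F=(\epsilon\,\omega_F,\ 1)+O(\epsilon^2),$$
where $\epsilon\,\omega_F$ is the first coordinate of $F_0$. The numbers
$\omega_F \in \C$ are $O(1)$. They depend continuously on the parameters
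$q$ and $\rho$, and they do not depend on the choices in Equation
\ref{rims}.

For $l=k \pm 1$, let $\ell_{kl}=|\zeta_l-\zeta_k|$ and
$e_{kl}=(\zeta_l-\zeta_k)/\ell_{kl}$. A dot denotes the real inner
product on $\C$. Up to $O(\epsilon^2)$, the angle at $P_k$ of a triangle
$P_kFF'$ is $\epsilon|\omega_F-\omega_{F'}|$, and the angle at $P_k$ of
a triangle $P_kP_lF$ is
$$\frac{\pi}{2}-\epsilon\Big((\omega_F-\lambda\zeta_k)\cdot e_{kl}
+\frac{h_l-h_k}{\lambda\,\ell_{kl}}\Big).$$
There are exactly four triangles of the second kind at $P_k$, two for
each $l$. Hence $\theta(P_k)=2\pi+\epsilon\,\Gamma_k+O(\epsilon^2)$,
where
\begin{align*}
\Gamma_k&=\beta_k+2\sum_{l=k\pm1}
\Big(\lambda\,\zeta_k\cdot e_{kl}
-\frac{h_l-h_k}{\lambda\,\ell_{kl}}\Big),\\
\beta_k&=\sum_{P_kFF'}|\omega_F-\omega_{F'}|
-\sum_{P_kP_lF}\omega_F\cdot e_{kl}.
\end{align*}
Since $e_{lk}=-e_{kl}$, summing over $k$ gives
$$\sum_k\Gamma_k=A-2\lambda\Lambda.$$
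Here $\Lambda$ is the perimeter of the polygon
$\zeta_0 \ldots \zeta_9$, and $A$ is the sum of all the terms
$|\omega_F-\omega_{F'}|$. The triangle $cP_1o$ alone shows that
$A \geq 1$, by the Needle Property. (The same triangle does this for the
other rim.)

Let $\gamma_k$ be the parameter of $P_k$. We solve the equations
$\Gamma_k=\gamma_k$. Their sum forces
$$\lambda=\Big(A-\sum\gamma_k\Big)\Big/2\Lambda.$$
This is bounded above and away from $0$, because
$|\sum\gamma_k| \leq 1/2$. What remains is a linear system for the
$h_k$. Its matrix is a weighted Laplacian on a cycle and its right side
has sum zero. So it has a unique solution with $h_0=0$, and this
solution is bounded and continuous. With these choices,
$$\theta(P_k)=2\pi+\epsilon\,\gamma_k+O(\epsilon^2).$$
This has the required signs at $\gamma_k=\pm\frac1{20}$, and the Angle
Lemma is proved.

\subsection{Proof of the Embedding Lemma}

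Fix a large $L$. The box $\cal B$ is compact and all the conditions
below are open, so $K$ and $\eta$ can be chosen uniformly.

\medskip
\noindent{\bf Step 1: The book.\/}
We check Nesting and Clearance for $B$. By the Core Lemma and the mirror
rule, we only need the cases involving a joint of a left station $j$.

Two edges of the same station either have equal sectors and nested
intervals, or have sectors with disjoint interiors. Edges of different
stations have disjoint intervals, except for those ending at $x_1'$ and
$y_1'$. The sectors of these run counterclockwise from $\hat a_{n-1/2}$
to $-(1,K^{-1})$ and from $-(1,K)$ to $\hat a_{1/2-n}$, so their
interiors are disjoint.

Now let $e$ be an edge of station $j$, and let $f$ be a core edge whose
interval meets $I(e)$. If $f$ starts at station $j$, or if $e$ ends at
$x_1'$, then the sectors have disjoint interiors. Otherwise $f$ starts
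at a station farther left. Then $I(e) \subset I(f)$, and $C(f)$ either
lies in $C(e)$ or misses its interior. This proves Nesting.

There are three new cases of Clearance.
\begin{itemize}
\item Suppose a core edge over $(k,m)$ passes a joint of station $j$.
Then $j \leq k$. Subtracting the displacement of the joint adds $0$ or
$K^{6j+2}$ to the first coordinate in Equation \ref{interp}. Up to
constant factors, the slope stays between $K^{6(m-k)-2}$ and
$K^{6(m-k)}$. This is inside the sector.
\item An edge ending at $x_j$ can pass only $u_j$ and $x_j'$. In both
cases the difference of displacements points along the positive first
axis.
\item An edge ending at $x_j'$ can pass only $u_j$, $x_j$ and, when
$j=1$, the joint $y_1'$. The multiple of $-K^{6j+2}$ dominates the first
coordinate of the difference, and the second coordinate is nonnegative.
So the difference is a nonzero vector in the closed second quadrant.
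\end{itemize}
These estimates are uniform even if $x_j$ and $x_j'$ have the same time.
By the Wedge and Spine Lemmas, the opened book $B$ is embedded.

\medskip
\noindent{\bf Step 2: A single handle.\/}
The vectors $T$ and $T'$ are combinations of $z$ and $c$ with bounded
coefficients. Use the basis $z/\epsilon\lambda$, $c/\epsilon\lambda'$,
$1$, $i$ of $\R^4$. After rescaling, the vectors in Equation \ref{rims}
have coordinates within $O(\epsilon^2)$ of those in the Drum Lemma. So
the drum is embedded.

Now project to $\C$ along $z$ and $c$. The vertex $o$ lands on the
negative real axis, and $P_1$ lands on the ray of argument $\pi/3$. The
other $17$ new vertices have arguments in $[\pi/6,\pi/3)$. So the plane
$zcP_1$ strictly separates them from $o$. Hence the triangles $zP_1o$
and $cP_1o$ meet the drum only in common faces, and the handle is
embedded. It remains so for small $\eta$.

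\medskip
\noindent{\bf Step 3: A handle and the rest.\/}
We first note that the directions of the $18$ new vertices of a handle
lie in the interior of the quarter-plane $U$. Their $N$-components are
positive because $\zeta_k$ and $\xi_k$ have positive imaginary parts for
$k \neq 0$. The $\hat c$-component of $Q_k$ is positive because $c$ has
height $L$. For $P_k$, the $\hat c$-components of $z$, $T$ and $\nu$ are
$0$, $O(\epsilon)$ and $1-o(1)$, and $\zeta_k$ has positive real part.

Let $e=zo$, and let $\Delta$ be the tetrahedron in the model spanned by
$z$, $o$, $c$ and $(0,0,N)$. Its slices are
$d_e(t)+U \subset W_e(t)$. Apply the linear map from the proof of the
Spine Lemma and let $\eta \to 0$. Each new vertex tends to a positive
combination of $c$ and $(0,0,N)$. So a functional that separates
$\Delta$ from a triangle of the model also separates the limit of the
handle from that triangle. The separation then persists for small
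$\eta$. The same remark applies to two handles.

Let $\tau \neq zco$ be a triangle of $B$, with spine edge $f$ and apex
$a$. We claim that $\Delta$ and $\tau$ are separated provided that
$a=c$ or $\hat a \notin U$. This proviso handles the points at infinity,
the case $f=e$, and the time of a common vertex. At any other time we
use the Wedge Lemma. If the sectors have disjoint interiors, then the
wedges are disjoint. If $W_e(t)$ is inside $W_f(t)$, then it misses the
rays of $f$. If $W_f(t)$ is inside $W_e(t)$, then $f$ is a core edge,
because $e$ is the longer of the two station edges with its sector. In
this case $W_f(t) \subset d_e(t)+{\rm int\/}\ C(f)$, which misses
$d_e(t)+U$. This proves the claim.

Likewise, two of the tetrahedra are separated if their edges have
sectors with disjoint interiors and their quarter-planes meet only at
$0$. This applies to the two front sites, and to the front and back
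sites of the same station.

Only one situation is left. The proviso can fail only when the site is a
back site and $a$ is the back apex of another station. Similarly, every
remaining pair of handles consists of a back handle and a handle of
another station. The back handle of the $j$th left station has all its
feet in
$$[-\sigma_j-L-1,\ -\sigma_j/2+1].$$
For large $L$, the feet of the other triangle or handle all lie on one
side of this interval. So a plane perpendicular to the spine separates
the two.

Thus any two triangles of the opened surface $\Sigma$ meet exactly in
their common face. This proves the Embedding Lemma, and with it Theorem
\ref{one}.

\newpage

\section{Discussion}

\subsection{Where the Area Is}

Here is a check on the construction. As $L \to \infty$, the core
triangles have vanishing angles along the spine, and their angles at
each of the $2n-2$ non-extreme apexes add up to $2\pi$. So their total
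area tends to $4\pi E-2\pi(2n-2)$. Each of the $2n+2$ sites accounts for
two more triangles that become ideal, and all the other triangles have
area tending to $0$. The total is $4\pi(E+2)=4\pi(g-1)$, as the
Gauss--Bonnet Theorem requires.

\subsection{Almost Disjoint Triangles}

Take $Y$ to be the full square and keep only the triangles
$u_jw_ma_{m-j+1/2}$. These are $n^2$ triangles on $4n-1$ points of
$\R^3$, and any two of them are disjoint or meet in a single common
vertex. So the maximum number of such triangles on $V$ points has order
$V^2$. G. K\'arolyi and J. Solymosi [{\bf KS\/}] obtained the lower
bound of order $V^{3/2}$ for this problem.

\subsection{What Remains}

We have shown that
$$\sqrt{12} \leq \liminf \frac{v(g)}{\sqrt g} \leq
\limsup \frac{v(g)}{\sqrt g} \leq 48.$$
I have not tried to optimize the $48$, most of which comes from the
drums. I do not know if the limit exists, or if the angle condition
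changes the leading constant. Also, the construction gives no control
over which hyperbolic surface is realized, so it is not a higher genus
version of the universality theorem in [{\bf DLST\/}].

\newpage

\section{References}

\setlength{\parskip}{0.6\baselineskip}

\noindent
[{\bf B\/}] U. Brehm, Oberwolfach report (1978)

\noindent
[{\bf DLST\/}] P. Doyle, F. Lander, R. E. Schwartz, S. Trettel,
{\it A Universal $8$-Vertex Origami Torus Triangulation\/},
arXiv 2611.21909 (2026)

\noindent
[{\bf DS\/}] P. Doyle, R. E. Schwartz, {\it Collapsibility and Near
Universality for Vertex Minimal Paper Tori\/}, arXiv 2510.12623 (2025)

\noindent
[{\bf KS\/}] G. K\'arolyi, J. Solymosi, {\it Almost disjoint triangles
in $3$-space\/}, Discrete Comput. Geom. {\bf 28\/} (2002) pp 577--583

\noindent
[{\bf L\/}] F. Lander, {\it The two most symmetric flat tori as
eight-vertex paper tori\/}, arXiv 2609.10703 (2026)

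\noindent
[{\bf M\/}] C. Miranda, {\it Un'osservazione su un teorema di
Brouwer\/}, Boll. Un. Mat. Ital. (2) {\bf 3\/} (1940) pp 5--7

\noindent
[{\bf MSW\/}] P. McMullen, C. Schulz, J. M. Wills, {\it Polyhedral
$2$-manifolds in $E^3$ with unusually large genus\/}, Israel J. Math.
{\bf 46\/} (1983) pp 127--144

\noindent
[{\bf R\/}] A. Rajwani, {\it Hyperbolic origami surfaces of arbitrary
genus\/}, arXiv 2611.40224 (2026)

\noindent
[{\bf RY\/}] G. Ringel, J. W. T. Youngs, {\it Das Geschlecht des
symmetrischen vollst\"andigen dreif\"arbbaren Graphen\/}, Comment. Math.
Helv. {\bf 45\/} (1970) pp 152--158

\noindent
[{\bf S\/}] R. E. Schwartz, {\it Vertex-Minimal Paper Tori\/},
arXiv 2507.14998 (2025)

\noindent
[{\bf Zi\/}] G. M. Ziegler, {\it Polyhedral surfaces of high genus\/},
in Discrete Differential Geometry, Oberwolfach Seminars {\bf 38\/},
Birkh\"auser (2008) pp 191--213

\noindent
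[{\bf Zo\/}] Z. Zou, {\it Vertex-minimal hyperbolic origami
$2$-torus\/}, arXiv 2509.18668 (2025)

\end{document}
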